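\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ec}{E^O_{\mathrm{conc}}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\loc}{\mathrm{loc}}

\title{The Sharp Threshold for Energy Concentration of\\ Equivariant Self-Gravitating Wave Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Preface}

We study $k$-equivariant wave maps from a $2+1$ dimensional spacetime into a surface of revolution $N$, coupled to Einstein's equations with coupling constant $\alpha$. Gudapati showed that the energy of this system cannot concentrate when $N$ has infinite area and satisfies the Grillakis condition. Andersson, Gudapati and Szeftel then proved global regularity for the same targets.

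We remove the Grillakis condition and determine exactly when concentration occurs. If $N$ is compact or has infinite area, there are smooth data whose energy concentrates \emph{if and only if}
\[ \alpha\,k\,\Area(N)<2\pi . \]
Below this threshold we construct an open set of such data. Their curvature blows up in finite time, although no circle of symmetry becomes trapped. For a compact target the concentrated energy is always an integer multiple of $k\Area(N)$, and a static solution bubbles off whenever it is nonzero.

\subsection*{Conventions}
The signature is $({-}{+}{+})$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for $A\lesssim B\lesssim A$. In Sections 2 and 3, $C$ may depend on the solution. In Section 4 it depends only on $N$, $k$ and $\alpha$. A \emph{ray} is a radial null curve.

\section{Introduction}

\subsection{Preliminaries and Definitions}

Let $N$ be a complete surface of revolution with metric $d\rho^2+f^2(\rho)d\phi^2$, where $f$ is smooth and odd and $f'(0)=1$. There are two cases. Either $f>0$ on $(0,\infty)$, and we put $\ell=\infty$. Or $N$ is a sphere: $f$ has a first positive zero $\ell$, is odd about $\ell$, and $f'(\ell)=-1$. Fix $\alpha>0$ and an integer $k\ge1$, and set
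\[ F=kf,\qquad G(u)=\int_0^uF,\qquad E_*=2\pi G(\ell)=k\Area(N)\in(0,\infty]. \]
We consider maps $U=(u(t,r),k\theta)$ on spacetimes with metric
\[ g=-e^{2\Omega}dt^2+e^{2\gamma}dr^2+r^2d\theta^2,\qquad u=\Omega=\gamma=0\ \text{ at } r=0 . \]
With $X_1=e^{-\Omega}\p_t$ and $X_2=e^{-\gamma}\p_r$, put
\[ p=X_1u,\quad q=X_2u,\quad s=\frac{F(u)}r,\quad \e=\tfrac12(p^2+q^2+s^2),\quad w=e^{-\gamma},\quad d\mu=\frac rw\,dr . \]
The Einstein-wave map system $\mathbf E_{\mu\nu}=\alpha\mathbf T_{\mu\nu}$ reduces to (see \cite{Gu})
\begin{equation}\label{sys}
\gamma_r=\alpha re^{2\gamma}\e,\qquad \gamma_t=\alpha ru_tu_r,\qquad \Omega_r=\alpha re^{2\gamma}(\e-s^2),\qquad \Box_gu=\frac{FF'(u)}{r^2}.
\end{equation}
By the first equation, the energy in the disc of radius $r$ is
\begin{equation}\label{Ew}
E(t,r):=2\pi\int_0^r\e\,d\mu=\frac{2\pi}{\alpha}\bigl(1-w(t,r)\bigr).
\end{equation}

Data $(u_0,p_0)$ at $t=0$ are \emph{admissible} if the following hold.
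\begin{itemize}
\item Both functions are $r^k$ times a smooth function of $r^2$.
\item For large $r$, $p_0=0$ and $u_0$ is a zero of $f$.
\item The solution of the constraint $(w^2)_r=-\alpha r(p_0^2+w^2u_{0,r}^2+s^2)$, $w(0)=1$, stays positive.
\end{itemize}
The last condition is asymptotic flatness. It forces the total energy to satisfy $E<2\pi/\alpha$. All data below are admissible.

Suppose the solution is smooth on $[0,T)$ with $T<\infty$, and let $O$ be the point $(T,0)$. Let $r=r_O(t)$ be the ingoing ray that ends at $O$. The energy $E^O(t)=E(t,r_O(t))$ inside this cone is nonincreasing. We say that the energy \emph{concentrates} if
\[ \Ec:=\lim_{t\to T}E^O(t)>0 . \]

If $N$ is compact and $\alpha E_*<2\pi$, there is a static solution $(u,w,\Omega)=(Q,w_Q,0)$, given by
\begin{equation}\label{Q}
rQ'=\frac{F(Q)}{w_Q},\qquad w_Q=1-\alpha G(Q),\qquad Q(1)=\frac\ell2 .
\end{equation}
The function $Q$ is a smooth odd function of $r^k$. It increases from $0$ to $\ell$ and has energy $E_*$. For large $r$ we have $\ell-Q\approx r^{-\kappa}$, with the corresponding bounds on derivatives, where
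\begin{equation}\label{kappa}
\kappa=\frac{k}{1-\alpha E_*/2\pi}>1 .
\end{equation}
Such solutions are known as sigma model strings \cite{Cl,CG}.

\subsection{Background and Overview of Previous Results}

\subsubsection*{Equivariant Wave Maps on Minkowski Space}
Shatah and Tahvildar-Zadeh \cite{STZ} proved global regularity for geodesically convex targets. Grillakis weakened convexity to
\begin{equation}\label{Gr}
\rho f'(\rho)+f(\rho)>0\qquad\text{for }\rho>0 .
\end{equation}
Struwe \cite{St} showed that a harmonic sphere bubbles off at any singularity. Decompositions into bubbles are due to C\^ote \cite{Co}, Jia and Kenig \cite{JK}, and Jendrej and Lawrie \cite{JL}. Singular solutions into $\mathbb S^2$ were constructed by Krieger, Schlag and Tataru \cite{KST} with finite regularity (see \cite{Ca} for other surfaces). Rodnianski and Sterbenz \cite{RS} and Rapha\"el and Rodnianski \cite{RR} constructed them from smooth data.

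\subsubsection*{Self-Gravitating Wave Maps}
The main theorem of Gudapati's thesis \cite{Gu} is that $\Ec=0$ when $k=1$, $N$ has infinite area and \eqref{Gr} holds. Conjecture (C3) of the thesis predicts that a static solution bubbles off at a singularity. The strongest large data result that we know is the following.

\begin{thm}[Andersson, Gudapati, Szeftel {\cite[\S1.5]{AGS}}]\label{AGS}
Let $k=1$, and assume \eqref{Gr} and $\int_0^\infty f=\infty$. Then the maximal Cauchy development of smooth, asymptotically flat, equivariant data of finite energy is smooth and geodesically complete.
\end{thm}

Scattering for small data is studied in \cite{DG,Gu2}. For a circularly symmetric scalar field with a negative cosmological constant, Cicortas \cite{Ci} proved that no singularity forms below the mass at which circles become trapped. We are not aware of an earlier proof of bubbling, or of singularity formation, for \eqref{sys}.

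\subsection{Overview of Results}

\begin{thm}[Quantization of energy]\label{A}
Let a solution be smooth on $[0,T)$, $T<\infty$.
\begin{enumerate}
\item[(i)] If $N$ is noncompact, then $\Ec=0$ or $\Ec\ge E_*$. In particular the energy never concentrates when $N$ has infinite area.
\item[(ii)] If $N$ is compact, then $\Ec=mE_*$ for an integer $m\ge0$. If $m\ge1$, there are $t_j\to T$ and $\lambda_j=o(T-t_j)$ such that $U(t_j+\lambda_jt,\lambda_jx)$ converges in $H^1_\loc(\R^{2+1})$ to the static map $(\pm Q,k\theta)$, and $w(t_j+\lambda_jt,\lambda_jr)\to w_Q(r)$ locally uniformly.
\item[(iii)] If $u_0=0$ for large $r$ and $E<2E_*$, then $\Ec=0$.
\end{enumerate}
\end{thm}

Part (i) removes \eqref{Gr} from the theorem of \cite{Gu}. Part (ii) proves (C3) for compact targets in the equivariant class. The next theorem shows that the thresholds $E_*$ and $2E_*$ are sharp whenever gravity allows the energy to exceed them.

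\begin{thm}[Concentration of energy]\label{B}
Let $N$ be compact, $\alpha E_*<2\pi$ and $\delta>0$. There is a nonempty set of data with $E<E_*+\delta$, open under smooth perturbations supported in any fixed compact set, with the following properties. The maximal time of existence $T$ is finite, and $\Ec=E_*$. There is a timelike curve $r=\lambda(t)$ such that
\[ \sup_r|u(t,r)-Q(r/\lambda(t))|\le\delta,\qquad \liminf_{t\to T}\frac{\lambda(t)}{(T-t)^{1+\delta}}>0,\qquad\lim_{t\to T}\frac{\lambda(t)}{T-t}=0 . \]
Along this curve the scalar curvature of $g$ is comparable to $\lambda^{-2}$.

If $\alpha E_*<\pi$, there are also data with $u_0=0$ for large $r$ and $E<2E_*+\delta$ for which $\Ec=E_*$.
\end{thm}

The proofs consist of the following steps.
\begin{enumerate}
\item A Gr\"onwall estimate along rays shows that no energy concentrates away from the axis. This is a short version of an argument in \cite{CTZ,STZ,Gu}.
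\item We select times at which the kinetic energy is small, as in \cite{St}, using the Morawetz vector field of \cite{Gu}. At these times the solution splits into bubbles and necks. The multiplier $FF'(u)$ of \cite{JK} shows that the necks carry no energy.
\item For Theorem \ref{B} we use the Bogomol'nyi field $W=q-s$ and a second order energy, as \cite{RS,RR} do on Minkowski space. In our gauge, $(p,W)$ solves a first order system whose coefficients are algebraic in $(r,u,w,p,W)$.
\item The multiplier estimates of \cite{RS,RR} use the explicit potential of the round sphere. We replace them by a time average, which rests on the RAGE theorem and works for every $f$ and $\alpha$. By \eqref{kappa}, the scaling mode $rQ'$ is square integrable even for $k=1$, so all $k$ are treated together.
\end{enumerate}

Together the two theorems give the final statement.

\begin{thm}[Sharp threshold]\label{C}
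Let $N$ be compact or of infinite area. The energy fails to concentrate for all data if and only if $\alpha k\Area(N)\ge2\pi$. It fails to concentrate for all data with $u_0=0$ for large $r$ if and only if $\alpha k\Area(N)\ge\pi$.

For $k=1$, the same conditions are necessary and sufficient for all the solutions in question to be smooth for all time.
\end{thm}

For the round unit sphere the first threshold is $\alpha k=\frac12$.

\section{The Equivariant Einstein-Wave Map System}

\subsection{Monotonicity of Energy}

Put $\sigma=\alpha r/w$ and $n=e^{\Omega-\gamma}$, so that rays satisfy $\dot r=\pm n$. Define
\[ a=X_2\Omega=\tfrac\sigma2(p^2+q^2-s^2),\qquad c=X_1\gamma=\sigma pq . \]
Then $[X_1,X_2]=aX_1-cX_2$, and \eqref{sys} gives
\begin{equation}\label{frame}
X_1q=X_2p+ap-cq,\qquad X_1p=X_2q+\Bigl(a+\frac wr\Bigr)q-cp-\frac{F's}{r}.
\end{equation}
In divergence form,
\begin{equation}\label{div}
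\p_t\Bigl(\frac{ru_t}{n}\Bigr)-\p_r(rnu_r)=-\frac{nFF'}{w^2r},\qquad \frac{n_r}n=-\frac{\alpha F^2}{w^2r},\qquad (w^2)_r=-2\alpha r\e .
\end{equation}
Let $L_\pm=X_1\pm X_2$ and $\varphi_\pm=\sqrt r\,L_\pm u$.

\begin{lem}\label{basic}
The total energy $E$ is conserved. With $w_-=1-\alpha E/2\pi$ we have $w_-\le w\le1$ and $w_-^2\le n\le1$. Moreover
\begin{equation}\label{flux}
L_\pm E(t,r)=\pm\pi(\varphi_\pm^2+rs^2),\qquad 2\pi\int_{r_1}^{r_2}|F(u)u_r|\,dr\le E(t,r_2)-E(t,r_1).
\end{equation}
\end{lem}

\begin{proof}
By finite speed of propagation, $u$ is constant and $\gamma_t=0$ for large $r$. So \eqref{Ew} gives the conservation of $E$ and the bounds on $w$. The bounds on $n$ follow from $-2\gamma_r\le n_r/n\le0$. The first formula in \eqref{flux} follows from \eqref{Ew} and $L_\pm\gamma=\sigma(pq\pm\e)$. The second follows from $\e\ge|qs|$.
\end{proof}

In particular $|\nabla r|=w\ge w_-$, so no circle is trapped. We obtain $r_O$ as the increasing limit of the ingoing rays that meet the axis at times $t'\uparrow T$. It satisfies $w_-^2(T-t)\le r_O(t)\le T-t$, and $E^O$ is nonincreasing by \eqref{flux}. Since $n_r\le0$, the distance in $r$ between two ingoing rays cannot decrease. So no other ingoing ray ends at $O$.

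\begin{lem}\label{ray}
Consider a future directed segment of an $L_\mp$ ray on which $u$ is bounded and $r\ge r_0$. Let $\Phi$ be the absolute change of $E(t,r)$ along it. Then
\begin{equation}\label{transport}
|\varphi_\pm(\mathrm{end})|\lesssim|\varphi_\pm(\mathrm{start})|+(\Phi/r_0)^{1/2}.
\end{equation}
Consequently, if $T<\infty$, then $\e$ is bounded on $[0,T)\times[r_0,\infty)$ for every $r_0>0$.
\end{lem}

\begin{proof}
From \eqref{frame},
\[ L_\mp\varphi_\pm=\pm(a\mp c)\varphi_\pm\mp\frac{w\varphi_\mp}{2r}-\frac{F's}{\sqrt r},\qquad a\mp c=\frac{\alpha}{2w}(\varphi_\mp^2-rs^2). \]
By \eqref{flux}, $\int(\varphi_\mp^2+rs^2)\,|dr|\lesssim\Phi$ along the segment. So the integrating factor is bounded, and Cauchy--Schwarz gives \eqref{transport}.

For $r\ge r_0/2$ and $t<T$, $u$ is bounded, because it is constant for large $r$ and $\int u_r^2\,r\,dr\lesssim1$. Now apply \eqref{transport} to segments that start at time $\max(0,T-r_0/2)$.
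\end{proof}

\subsection{The Cauchy Problem}

\begin{pro}\label{local}
Admissible data have a unique smooth solution on a maximal interval $[0,T)$, and uniqueness holds inside backward cones. If $T<\infty$, then $\e$ is unbounded on $[0,T)\times(0,\infty)$.
\end{pro}

\begin{proof}
Local existence and uniqueness are the theorem of \cite{CBG}; see \cite[\S\S1.2, 4]{AGS} for the coordinates $(t,r)$.

Suppose that $T<\infty$ and $\e$ is bounded. Then $U$ is constant outside a fixed ball, and takes values in a compact part of $N$, which we embed isometrically in a Euclidean space. In Cartesian coordinates $x$, put $\Pi=X_1U$ and $V=(1-w^2)x/r^2$. The inverse spatial metric is $\bar g^{ij}=\delta^{ij}-x^iV^j$, and
\begin{gather*}
\operatorname{div}V=2\alpha\e,\qquad\operatorname{curl}V=0,\qquad w^2=1-x\cdot V,\qquad c=\alpha\,\Pi\cdot(x\cdot\nabla U),\\
\nabla\Omega=\alpha w^{-2}(\e-s^2)x,\qquad x_is^2=x_i|\nabla U|^2-x_j\,\p_iU\cdot\p_jU .
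\end{gather*}
Hence $\nabla\Omega$, $\nabla\bar g$ and $c$ are bounded. By Moser's inequalities and induction on $j$, their $H^j$ norms on the ball are at most $C_j(1+\|(\Pi,\nabla U)\|_{H^j})$.

The wave map equation is a symmetric hyperbolic system for $(\Pi,\nabla U)$. Its coefficients are built from $e^\Omega$, $\bar g$, their spatial gradients and $c$. It does not involve $\Omega_t$. The usual commutator estimates and Gr\"onwall's lemma therefore bound every $H^j$ norm on $[0,T)$. The solution then extends smoothly to $t=T$ and beyond, which contradicts maximality.
\end{proof}

\begin{pro}\label{reg}
Let $k=1$. If the maximal time $T$ is finite, then $\Ec>0$.
\end{pro}

\begin{proof}
Suppose $\Ec=0$. Choose $\tau<T$ and $r_1>r_O(\tau)$ such that $E(\tau,r_1)$ is very small. Let $\mathcal S$ be the part of $\{\tau\le t<T\}$ inside the ingoing ray from $(\tau,r_1)$. It contains $[\tau,T)\times[0,r_1-r_O(\tau)]$, and $|u|$ is small in $\mathcal S$ by \eqref{flux}.

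Change $f$ outside a fixed neighbourhood of $0$ so that it is increasing and unbounded. Cut off the data at time $\tau$ outside $r\le r_1$, keeping the energy small. Theorem \ref{AGS} applies to the new problem, and by uniqueness $\mathcal S$ embeds in the resulting complete spacetime.

Along the ingoing null geodesic from $(\tau,r_1)$, $r$ is a concave and initially decreasing function of the affine parameter, by Raychaudhuri's equation. So this geodesic reaches the axis. Thus $\mathcal S$ lies between the initial surface and the past cone of a regular point, and is relatively compact. The frame $(X_1,X_2)$ is determined by $\nabla r$, and $|\nabla r|\ge w_-$ in $\mathcal S$. So $\e$ is bounded in $\mathcal S$. By Lemma \ref{ray} it is bounded everywhere, which contradicts Proposition \ref{local}.
\end{proof}

\section{Non-Concentration and Quantization of Energy}

Until the proof of Theorem \ref{A} we assume that $u$ is bounded in the cone $\{r\le r_O(t)\}$.

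\subsection{Non-Concentration of Energy Away from the Axis}

\begin{lem}\label{ext}
For every $\vartheta\in(0,1)$, $\ E^O(t)-E(t,\vartheta r_O(t))\to0$ as $t\to T$.
\end{lem}

\begin{proof}
Fix $\tau<T$ and put $\Phi(t,r)=E^O(\tau)-E(t,r)$. Let $(t,r)$ lie in the cone, with $t$ so close to $T$ that the ingoing ray through $(t,r)$ has radius at least $2r$ at time $\tau$. This ray stays in the cone, so the energy lost along it is at most $\Phi(t,r)$. By \eqref{transport}, $r\varphi_+^2\lesssim C_\tau r+\Phi$ at $(t,r)$.

Along the same ray, with $\rho$ denoting the radius,
\[ \int F^2\,\frac{d\rho}\rho+\int|F|\,|L_-u|\,d\rho\lesssim\Phi(t,r). \]
The first integral provides a point of radius in $[r,2r]$ where $F^2\lesssim\Phi(t,r)$. The second bounds the oscillation of $F^2$. So $F^2\lesssim\Phi$ at $(t,r)$, and \eqref{flux} gives
\[ -rL_+\Phi\le C(\Phi+C_\tau r), \]
with $C$ independent of $\tau$.

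Now let $r=\vartheta r_O(t)$, and follow the outgoing ray from $(t,r)$ to the boundary of the cone. It arrives at a radius at most $r_O(t)$, where $\Phi\le E^O(\tau)-\Ec$. Gr\"onwall's lemma in the variable $\log r$ yields
\[ E^O(t)-E(t,r)\le\Phi(t,r)\le\vartheta^{-C}\bigl(E^O(\tau)-\Ec+C_\tau r_O(t)\bigr). \]
Let $t\to T$, and then $\tau\to T$.
\end{proof}

Put $\psi=FF'$, and define
\[ \mathcal K(t)=\int_0^{r_O(t)}p^2\,d\mu,\qquad \mathcal J(t)=\int_0^{r_O(t)}e^\Omega\Bigl(\psi'(u)q^2+\frac{\psi^2(u)}{r^2}\Bigr)d\mu . \]

\begin{lem}\label{times}
There are times $t_j\to T$ such that
\[ \sup_{0<h\le(T-t_j)/2}\ \frac1h\int_{t_j-h}^{t_j+h}\mathcal K\,dt\to0,\qquad \mathcal K(t_j)\to0,\qquad\limsup_j\mathcal J(t_j)\le0 . \]
\end{lem}

\begin{proof}
Multiply the wave equation in \eqref{div} by $ru_r$ and by $\psi(u)$. We obtain
\begin{align}
\p_t\Bigl(\frac{r^2u_tu_r}n\Bigr)-\p_r\Bigl(\frac{r^2u_t^2}{2n}+\frac{r^2nu_r^2}2-\frac{nF^2}{2w^2}\Bigr)&=-\frac{ru_t^2}n,\label{mor}\\
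\p_t\Bigl(\frac{\psi ru_t}n\Bigr)-\p_r(\psi rnu_r)&=-\frac{re^\Omega}w\Bigl(\psi'(q^2-p^2)+\frac{\psi^2}{r^2}\Bigr).\label{jk}
\end{align}
In \eqref{mor} the terms with derivatives of the metric cancel. This follows from the formula for $n_r$ and from $\p_r\log(n/w^2)=\alpha r(u_t^2/n^2+u_r^2)$.

Integrate both identities over the part of the cone above $t=\tau$. The terms on a slice are bounded by $C\int_0^{r_O}r\e\,d\mu$, which is $o(T-t)$ by Lemma \ref{ext}. On the null boundary both integrands are bounded by $Cr(\varphi_-^2+rs^2)$. So they contribute at most $Cr_O(\tau)(E^O(\tau)-\Ec)$. Hence $\int_\tau^T\mathcal K\,dt$ and $\int_\tau^T\mathcal J\,dt$ are both $o(T-\tau)$.

Let $d\to0$. By the weak type $(1,1)$ maximal inequality, $\sup_{h\le d}h^{-1}\int_{t-h}^{t+h}\mathcal K=o(1)$ for all $t\in[T-2d,T-d]$ outside a set of measure $o(d)$. Since $\mathcal J$ is bounded, its mean over the remaining times is $o(1)$. Choose one of them at which $\mathcal J\le o(1)$. The claim about $\mathcal K(t_j)$ follows by letting $h\to0$.
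\end{proof}

\subsection{Non-Concentration of Energy without the Grillakis Condition}

\begin{lem}\label{cpt}
Let $t_j$ be as above and $\lambda_j=o(T-t_j)$. Put $u_j(t,r)=u(t_j+\lambda_jt,\lambda_jr)$, and define $w_j,\Omega_j,n_j$ likewise. Along a subsequence the following hold.
\begin{enumerate}
\item[(a)] $(u_j,w_j)$ converges locally uniformly on $\R\times(0,\infty)$ to a pair $(u_\infty(r),w_\infty(r))$. We have $u_j\to u_\infty$ in $H^1_\loc(\R\times(0,\infty))$ and $u_j(0,\cdot)\to u_\infty$ in $H^1_\loc(0,\infty)$. The oscillation of $\Omega_j(0,\cdot)$ on compact subintervals of $(0,\infty)$ tends to $0$.
\item[(b)] Either $u_\infty$ is a constant zero of $F$, or $N$ is compact and $u_\infty$ runs monotonically between two consecutive zeros. In the second case $rw_\infty|u_\infty'|=|F(u_\infty)|$, the limit has energy $E_*$, and for the limit
\begin{equation}\label{zero}
\int_0^\infty\Bigl(\psi'q^2+\frac{\psi^2}{r^2}\Bigr)d\mu=0 .
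\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The system is invariant under reparametrization of time. We reparametrize, fixing $t=0$, so that $n_j(t,1)=1$. This change is uniformly bi-Lipschitz and does not affect the conclusions.

By Lemma \ref{times}, $\p_tu_j\to0$ in $L^2_\loc$. The energy bound makes $u_j$ equicontinuous away from the axis. So a subsequence converges to some $u_\infty(r)$, locally uniformly and weakly in $H^1_\loc$. The $w_j$ are bounded and monotone in $r$, and $\p_tw_j\to0$ in $L^1_\loc$ by \eqref{sys}. So we may assume $w_j\to w_\infty(r)$ in $L^1_\loc$. By \eqref{div}, $n_j$ then converges boundedly and in $L^1_\loc$ to
\[ n_\infty(r)=\exp\Bigl(-\alpha\int_1^r\frac{F^2(u_\infty)}{w_\infty^2}\,\frac{d\rho}\rho\Bigr). \]
Test the wave equation \eqref{div} with $\chi(u_j-u_\infty)$, where $0\le\chi\in C_c^\infty(\R\times(0,\infty))$. This gives $\iint\chi rn_j\,\p_ru_j\,(\p_ru_j-u_\infty')\to0$. Since $n_ju_\infty'$ converges strongly, we get $\p_ru_j\to u_\infty'$ in $L^2_\loc$.

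We can now pass to the limit in \eqref{div} and \eqref{mor}. Thus $w_\infty$ is continuous, $u_\infty$ is $C^1$, and $n_\infty(r^2u_\infty'^2-F^2/w_\infty^2)$ is constant. This constant is integrable against $dr/r$, so it vanishes. Hence $rw_\infty|u_\infty'|=|F(u_\infty)|$, and \eqref{div} shows that $n_\infty/w_\infty$ is constant.

By \eqref{flux} and the monotonicity in $r$,
\[ w_j(t',r+C|t-t'|)\le w_j(t,r)\le w_j(t',r-C|t-t'|). \]
Since $w_\infty$ is continuous, $w_j\to w_\infty$ locally uniformly. The same then holds for $n_j$, which gives the claim about $\Omega_j=\log(n_j/w_j)$. By \eqref{Ew}, the energies of annuli converge at $t=0$. Together with weak convergence, this gives the strong convergence of $u_j(0,\cdot)$. This proves (a).

Since $|r\p_rF(u_\infty)|\lesssim|F(u_\infty)|$, the function $F(u_\infty)$ vanishes everywhere or nowhere. In the second case $u_\infty$ is strictly monotone and bounded. Its limits at $0$ and $\infty$ are zeros of $F$, because $\int F^2dr/r<\infty$. So $N$ is compact, and the energy is $2\pi\int|Fu_\infty'|\,dr=E_*$. Finally $(rw_\infty u_\infty')'=\psi/(w_\infty r)$. So the integrand of \eqref{zero} is $(\psi\,rw_\infty u_\infty')'dr$, and the boundary terms vanish.
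\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By \eqref{flux}, $u$ is bounded in the cone if $N$ is compact, if $\Ec<E_*$, or under the hypotheses of (iii). So we may assume that it is bounded.

Choose $\delta_0>0$ such that $\psi'\ge k^2/2$ and $\psi^2\ge k^2F^2/2$ within distance $\delta_0$ of the zeros of $F$. Call a sequence $\lambda_j\le r_O(t_j)$ \emph{active} if $u(t_j,\lambda_j)$ is at distance at least $\delta_0$ from these zeros. For an active sequence the energy of the annulus $[\lambda_j/2,\lambda_j]$ is bounded below. So $\lambda_j=o(T-t_j)$ by Lemma \ref{ext}, and Lemma \ref{cpt} produces a nonconstant limit of energy $E_*$.

Passing to subsequences, extract active sequences one at a time, each with ratio to the earlier ones tending to $0$ or $\infty$. Each carries energy $E_*$. So the process stops with $m\ge0$ sequences, which we order as $\lambda_j^1\ll\dots\ll\lambda_j^m$. Define the neck region
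\[ \mathcal N_j^M=(0,r_O(t_j))\setminus\bigcup_i\,[\lambda^i_j/M,\,M\lambda^i_j]. \]
If $M$ and then $j$ are large, $u(t_j,\cdot)$ is within $\delta_0$ of a zero on $\mathcal N_j^M$. Otherwise a diagonal argument would give a further active sequence.

On $\mathcal N^M_j$ the integrand of $\mathcal J(t_j)$ therefore controls $q^2+s^2$. By Lemma \ref{cpt}(a) and \eqref{zero}, the contribution of the $m$ intervals to $\mathcal J(t_j)$ tends to $0$ as $j\to\infty$ and then $M\to\infty$. Lemma \ref{times} now gives
\[ \lim_{M\to\infty}\limsup_{j\to\infty}\int_{\mathcal N^M_j}\e(t_j)\,d\mu=0 . \]
Hence $\Ec=mE_*$ if $m\ge1$, and $\Ec=0$ if $m=0$.

If $N$ is noncompact, then $m=0$ by Lemma \ref{cpt}(b). This proves (i). Under the hypotheses of (iii), \eqref{flux} keeps $\sup|u|$ strictly below $\ell$, so again $m=0$.

Let $m\ge1$, and consider the limit at the innermost scale $\lambda_j^1$. The necks carry no energy, so $w_\infty(0+)=1$. Then $u_\infty(0+)=0$ by \eqref{flux}. Since $-w_\infty'=\alpha|Fu_\infty'|$, the limit solves the equations \eqref{Q}, up to sign and dilation. Finally, $w_j\to w_\infty$ shows that the energy near the axis is uniformly small on bounded time intervals. So the convergence extends across the axis.
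\end{proof}

\section{Concentration of Energy}

In this section $N$ is compact, $\alpha E_*<2\pi$, and $u=\ell$ for large $r$. We write $\|\cdot\|$ for the norm of $L^2(d\mu)$. Fix $\beta\in(1,\kappa)$, say $\beta=(1+\kappa)/2$.

\subsection{The Bogomol'nyi Field}

Put $W=q-s$. Since $\e=\frac12(p^2+W^2)+qs$, we get from \eqref{Ew} and \eqref{sys}
\begin{equation}\label{excess}
w=1-\alpha G(u)-\frac\alpha2\int_0^r(p^2+W^2)\,d\mu,\qquad \p_t\int_0^r(p^2+W^2)\,d\mu=2e^\Omega rpW .
\end{equation}
So $\eps^2:=\|p\|^2+\|W\|^2$ is conserved, and $E=E_*+\pi\eps^2$. Define
\[ H=\frac1r\Bigl(F'+\frac{\alpha F^2}w\Bigr),\qquad A=X_2-H,\qquad B=X_2+\frac wr+H . \]
We have $X_1s=F'p/r$ and $X_2s=(F'q-ws)/r$. Substituting these into \eqref{frame} gives
\begin{equation}\label{first}
Y:=X_1W=Ap+Z_1,\qquad P:=X_1p=BW+Z_2,
\end{equation}
where
\[ Z_1=\tfrac\sigma2\,p\,(p^2-W^2-2sW),\qquad Z_2=\tfrac\sigma2\bigl(s(3W^2-p^2)+W(W^2-p^2)\bigr). \]
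Put
\[ z=|p|+|W|,\qquad\Gamma=(|F|+rz)z . \]
Then $|a|+|c|\lesssim\Gamma$ and $|Z_1|+|Z_2|\lesssim\Gamma z$.

In the next two lemmas $t$ is fixed, and $\lambda$ is any radius with $u(t,\lambda)=\ell/2$. We write $x=\log(r/\lambda)$ and
\[ \omega=\min\bigl\{(r/\lambda)^{1/2},(r/\lambda)^{-\beta}\bigr\}. \]
Note that $\|\omega\|\approx\lambda$, because $\beta>1$.

\begin{lem}\label{orb}
As $\eps\to0$, $\ \sup_r\bigl(|u-Q(r/\lambda)|+|w-w_Q(r/\lambda)|+|\Omega|\bigr)\to0$, uniformly over all solutions and times.
\end{lem}

\begin{proof}
By \eqref{excess},
\[ u_x=\frac{F(u)}{1-\alpha G(u)}+O(\eps^2)+\frac{rW}w,\qquad\|rW\|_{L^2(dx)}\le\eps . \]
Gr\"onwall's lemma shows that $u$ is close to $Q$ on any fixed interval $|x|\le X$. By \eqref{flux}, the total variation of $\int_0^u|F|$ is at most $G(\ell)+\eps^2/2$. For large $X$, almost all of it is spent in $|x|\le X$. So $u$ stays near $0$ for $x\le-X$, and near $\ell$ for $x\ge X$. The claim for $w$ follows from \eqref{excess}. Finally $|\Omega|\lesssim\int(z^2+|sW|)\,d\mu\lesssim\eps$.
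\end{proof}

\begin{lem}\label{hardy}
Let $\eps$ be small. Put $J=\exp\int_\lambda^r(H/w)\,dr$ and $p^\perp=p-p(t,\lambda)J$. Then $J\lesssim\omega$, $J\approx1$ on $[\lambda/2,\lambda]$, and
\[ \|W/r\|+\|W_r\|+\|W\|_\infty\lesssim\|BW\|,\qquad\|p^\perp/r\|+\|p^\perp_r\|+\|p^\perp\|_\infty\lesssim\|Ap\| . \]
\end{lem}

\begin{proof}
We have $\p_x\log J=rH/w$. For $Q$ this function tends to $k$ as $x\to-\infty$, and to $-\kappa$ as $x\to\infty$. By Lemma \ref{orb} it is bounded, and for a fixed $X$ it is at least $\frac12$ on $x\le-X$ and at most $-\beta$ on $x\ge X$. This gives the bounds on $J$.

Now use
\[ \p_x\Bigl(\frac{p^\perp}J\Bigr)=\frac{rAp}{wJ},\qquad \p_x(rJW)=rJ\,\frac{rBW}w . \]
Integrate the first identity from $x=0$. Integrate the second from $-\infty$ when $x\le0$, and from $+\infty$ when $x\ge0$. This expresses $p^\perp$ and $W$ as integrals of $rAp$ and $rBW$, against kernels bounded by $Ce^{-\min(1/2,\,\beta-1)|x-x'|}$. Young's inequality gives the bounds in $L^2(dx)$ and $L^\infty$. The definitions of $A$ and $B$ then bound the derivatives.
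\end{proof}

\subsection{The Bootstrap Assumption}

Let $K,R\ge1$ be parameters, and put
\[ \eta=K^{-1}+KR^{1-\beta}+K^2R\,\eps . \]
We make $\eta$ small by choosing first $K$, then $R$, then $\eps$. Implicit constants do not depend on these three numbers. For a smooth curve $\lambda(t)$ with $u(t,\lambda(t))=\ell/2$, define
\[ \nu=\lambda\,p(t,\lambda),\qquad b^2=\int_0^{R\lambda}(p^2+W^2)\,d\mu,\qquad D=\frac{Kb^2}\lambda,\qquad\mathcal D^2=\|Ap\|^2+\|BW\|^2 . \]
Note that $b\le\eps$. The bootstrap assumption is
\begin{equation}\label{boot}
\nu>0,\qquad\mathcal D\le D .
\end{equation}
Put $\Xi=|Y|+|P|+|W|/r$.

\begin{lem}\label{mod}
If \eqref{boot} holds and $\eta$ is small, then
\begin{gather}
\nu\approx b,\qquad -\dot\lambda\approx b,\qquad\lambda|\dot b|\lesssim\eta b^2,\label{ode}\\
z+\Gamma\lesssim\frac b\lambda\,\omega+D\lesssim\frac b\lambda,\qquad\|\Gamma z\|+\|z^2\|\lesssim\eta D,\qquad\|\Xi\|\lesssim D .\label{size}
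\end{gather}
\end{lem}

\begin{proof}
By Lemma \ref{hardy}, the $L^2$ norm of $(p^\perp,W)$ on $r\le R\lambda$ is $O(R\lambda D)=O(\eta b)$. The norm of $p(t,\lambda)J$ there is comparable to $\nu$. So $\nu\approx b$, and
\[ |p|\lesssim\frac b\lambda\,\omega+D,\qquad|W|\lesssim D . \]
Differentiating $u(t,\lambda)=\ell/2$ gives
\[ \dot\lambda=-\frac{n\,\nu}{F(\ell/2)+\lambda W(t,\lambda)} . \]
Since $\lambda|W|\lesssim\eta$, we get $-\dot\lambda\approx b$.

Put $\xi=R^{1-\beta}+KRb$. At $r=R\lambda$ we have $rz\lesssim b\xi$. So by \eqref{excess},
\[ |(b^2)^{\textstyle\cdot}|\lesssim\bigl(r|pW|+R|\dot\lambda|\,rz^2\bigr)\big|_{r=R\lambda}\lesssim\frac{b^3}\lambda(K\xi+\xi^2)\lesssim\eta\,\frac{b^3}\lambda . \]

For $v=p^\perp$ or $v=W$ we have $rv^2\lesssim\|v\|\,\|v_r\|\lesssim\eps D$. Also $r(b\omega/\lambda)^2\le b^2/\lambda$. Thus $rz^2\lesssim D$, which gives the pointwise bound on $\Gamma$. Next, $\|\omega z\|\lesssim b+\lambda D\lesssim b$. Hence
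\[ \|\Gamma z\|+\|z^2\|\lesssim\frac{b^2}\lambda+\eps D\lesssim\eta D . \]
The bound on $\Xi$ now follows from \eqref{first} and Lemma \ref{hardy}.
\end{proof}

\subsection{The Second Order Energy}

Define
\[ S=\Sigma(u,w)\frac{p^2}r,\qquad\Sigma=-F''-\frac{3\alpha FF'}w-\frac{2\alpha^2F^3}{w^2}. \]
Since $F$ is odd about each of its zeros, and these are simple, we have $|F''|\lesssim|F|$. So $|\Sigma|+|\p_w\Sigma|\lesssim|F|$. The modified energy is
\[ \mathcal H=\tfrac12\bigl(\|Y\|^2+\|P\|^2\bigr)-\int WS\,d\mu . \]

\begin{lem}\label{energy}
If \eqref{boot} holds and $\eta$ is small, then
\begin{equation}\label{second}
X_1Y=AP+S+\mathcal R_1,\qquad X_1P=BY+\mathcal R_2,\qquad|\mathcal R_1|+|\mathcal R_2|\lesssim\Gamma\,\Xi+\Gamma^2z+z^3 .
\end{equation}
Moreover
\[ |\mathcal H-\tfrac12\mathcal D^2|\lesssim\eta D^2,\qquad|\dot{\mathcal H}|\lesssim\frac b\lambda\Bigl(\int\omega\,\Xi^2d\mu+\eta D^2\Bigr). \]
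\end{lem}

\begin{proof}
Apply $X_1$ to \eqref{first}, and use $[X_1,X_2]=aX_1-cX_2$ and $X_1w=-wc$. The equations \eqref{second} hold with
\begin{align*}
S+\mathcal R_1&=aP-cX_2p-(X_1H)p+X_1Z_1,\\
\mathcal R_2&=aY-cX_2W+(X_1H-wc/r)W+X_1Z_2 .
\end{align*}
In these we substitute
\begin{gather*}
X_2p=Y+Hp-Z_1,\qquad X_2W=P-(w/r+H)W-Z_2,\\
X_1H=\Bigl(F''+\frac{2\alpha FF'}w\Bigr)\frac pr+\frac{\alpha F^2c}{wr},\qquad c=\frac{\alpha Fp}w+\sigma pW .
\end{gather*}
We find $-cHp-(X_1H)p=S+O(z^3)$ and $|X_1H|\lesssim\Gamma/r$. Each $Z_i$ is $\sigma$ times a cubic polynomial in $(s,p,W)$ that is at most linear in $s$. Since $X_1\sigma=c\sigma$ and $X_1s=F'p/r$, we get
\[ |X_1Z_i|\lesssim\Gamma^2z+z^3+\Gamma(|Y|+|P|). \]
This proves the bound in \eqref{second}.

The estimate on $\mathcal H-\frac12\mathcal D^2$ follows from \eqref{size}. Indeed $\|Z_i\|\lesssim\eta D$, and $|\int WS\,d\mu|\lesssim\|W/r\|\,\|\Gamma z\|$.

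For compactly supported $v$ we have
\[ \frac d{dt}\int v\,d\mu=\int e^\Omega(X_1+c)v\,d\mu,\qquad\int e^\Omega\Bigl(X_2+\frac wr+a\Bigr)v\,d\mu=0 . \]
Also $Y\,AP+P\,BY=(X_2+w/r)(YP)$. The terms $YS$ coming from the two parts of $\mathcal H$ cancel, and we are left with
\[ \dot{\mathcal H}=\int e^\Omega\Bigl(Y\mathcal R_1+P\mathcal R_2-aYP+\frac c2(Y^2+P^2)-W(X_1+c)S\Bigr)d\mu . \]
From $X_1S=\bigl((p\,\p_u\Sigma-wc\,\p_w\Sigma)p^2+2\Sigma pP\bigr)/r$ we get
\[ r|(X_1+c)S|\lesssim z^3+\Gamma^2z+\Gamma|P| . \]
Therefore $|\dot{\mathcal H}|\lesssim\int\Xi\,(\Gamma\,\Xi+\Gamma^2z+z^3)\,d\mu$. By \eqref{size}, $\|\Gamma^2z+z^3\|\lesssim\eta Db/\lambda$ and $\Gamma\lesssim(b/\lambda)(\omega+\eta)$. The lemma follows.
\end{proof}

The term $\int\omega\,\Xi^2d\mu$ need not be small at a given time. We show that it is small on average, because the linearized flow carries $(Y,P)$ away from the soliton.

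\begin{lem}\label{avg}
For each $\delta_1>0$ there are $M\ge1$ and $\eta_0>0$ with the following property. If $\eta\le\eta_0$ and \eqref{boot} holds on $[t_0,t_0+M\lambda(t_0)]$, then
\[ \frac1{M\lambda(t_0)}\int_{t_0}^{t_0+M\lambda(t_0)}\!\!\int\omega\,\Xi^2\,d\mu\,dt\le\delta_1D(t_0)^2 . \]
\end{lem}

\begin{proof}
\emph{Step 1: the linear flow.} A subscript $Q$ denotes coefficients evaluated at the static solution. The operator $\mathbb D(Y,P)=(A_QP,B_QY)$ is skew-symmetric on $C_c^\infty(0,\infty)^2\subset L^2(d\mu_Q)^2$. Conjugate it by $\sqrt r$, and use the variable $\varrho=\int_0^r dr/w_Q$. Then $A_Q$ and $B_Q$ become $\p_\varrho-\tilde H$ and $\p_\varrho+\tilde H$, where $\tilde H=H_Q+w_Q/2r$.

This is a one dimensional Dirac operator, with $\tilde H\sim(k+\frac12)/\varrho$ at $0$. It is in the limit point case at both ends, and so it is essentially skew-adjoint \cite{We}.

Consider an eigenvector with eigenvalue $i\zeta\ne0$. Its first component solves $-y''+(\tilde H^2-\tilde H')y=\zeta^2y$. The potential is $O(\varrho^{-2})$ at infinity, so this equation has no nonzero $L^2$ solution. The kernel of $\mathbb D$ is spanned by $(0,J_Q)$, where $J_Q=rQ'$, because the solution $1/(rJ_Q)$ of $B_QY=0$ is not in $L^2$ near $0$. Thus $\mathbb D$ has purely continuous spectrum on the orthogonal complement of $(0,J_Q)$.

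Suppose that $P=B_QW$ with $P,W/r\in L^2$. Then $(rJ_QW)_r\,dr=J_QP\,d\mu_Q$, and $rJ_Q$ is bounded. So
\[ P\perp J_Q,\qquad W=\frac1{rJ_Q}\int_0^rJ_QP\,d\mu_Q . \]
For a compact interval $I\subset(0,\infty)$, this formula defines a Hilbert--Schmidt map $P\mapsto W|_I$.

The RAGE theorem \cite[Theorem 5.8]{CFKS} says the following. If $\mathcal C$ is compact, then $M^{-1}\int_0^M\|\mathcal Ce^{t\mathbb D}v\|^2dt\to0$ as $M\to\infty$, uniformly over unit vectors $v$ in the continuous subspace. Consequently, every solution of $\p_t(Y,P)=\mathbb D(Y,P)$ with $P=B_QW$ as above satisfies
\begin{equation}\label{rage}
\frac1M\int_0^M\|W\|^2_{L^2(I)}\,dt\le\epsilon_I(M)\,\|(Y,P)\|^2,\qquad\text{where }\lim_{M\to\infty}\epsilon_I(M)=0 .
\end{equation}

\emph{Step 2: passing to the limit.} Fix $M$, and take a sequence of solutions with $\eta\to0$. Normalize $t_0=0$ and $\lambda(0)=1$. By \eqref{ode}, $\lambda(t)\to1$ and $D(t)/D(0)\to1$ on $[0,M]$. By Lemma \ref{orb} and \eqref{size}, $(u,w,\Omega)\to(Q,w_Q,0)$ and $\Gamma\to0$ uniformly.

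Divide $W$, $Y$, $P$ by $D(0)$, keeping the same names, so that $\|\Xi\|\lesssim1$. After this division, $Z_i$ and $\mathcal R_i$ tend to $0$ in $L^2$, by \eqref{size}. So does $S$, on compact subsets of $r>0$, because there $|S|\lesssim b^2=D/K$ before the division. Hence \eqref{second} becomes
\begin{equation}\label{lin}
\begin{aligned}
\p_t\Bigl(\frac Yw\Bigr)-\p_r(e^\Omega P)&=-\frac{e^\Omega H}wP+o(1),\\
\p_t\Bigl(\frac Pw\Bigr)-\p_r(e^\Omega Y)&=e^\Omega\Bigl(\frac1r+\frac Hw\Bigr)Y+o(1),
\end{aligned}
\end{equation}
with errors in $L^2_\loc([0,M]\times(0,\infty))$.

Along a subsequence, $(Y,P)$ converges weakly. Also $W$ converges strongly in $L^2_\loc$, since it is bounded in $H^1_\loc$. The limit is a weak solution of $\p_t(Y,P)=\mathbb D(Y,P)$ in $L^\infty_tL^2$, with $P=B_QW$ and $W/r\in L_t^\infty L^2$. By essential skew-adjointness it is given by the unitary group. So \eqref{rage} yields
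\begin{equation}\label{low}
\limsup\frac1M\int_0^M\|W\|^2_{L^2(I)}\,dt\lesssim\epsilon_I(M).
\end{equation}

\emph{Step 3: the top order terms.} From \eqref{lin}, $Y=X_1W$ and $P=BW+o(1)$ we obtain, with errors in $L^1_\loc$,
\begin{align*}
\p_t\Bigl(\frac{rYP}w\Bigr)-\tfrac12\p_r\bigl(e^\Omega r(Y^2+P^2)\bigr)&=-\tilde H\,\frac{e^\Omega r}w(P^2-Y^2)+o(1),\\
\p_t\Bigl(\frac{rWY}w\Bigr)-\p_r\bigl(e^\Omega rWP\bigr)&=-\frac{e^\Omega r}w(P^2-Y^2)+o(1).
\end{align*}
Given $\delta_2>0$, choose a compact interval $I_0\subset(0,\infty)$ outside which $\omega\le\delta_2$. Choose $\chi\in C_c^\infty(0,\infty)$ with $\chi'\ge\mathbf 1_{I_0}-\delta_2$. This is possible because $\chi$ may return to zero very slowly. Let $I$ contain $I_0$ and the support of $\chi$.

Multiply the first identity by $\chi$ and the second by $\chi\tilde H$. Subtract and integrate. The right hand sides cancel, and we get
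\[ \int_0^M\!\!\int\chi'e^\Omega(Y^2+P^2)\,r\,dr\,dt\le C_\chi\Bigl(1+\int_0^M\|W\|_{L^2(I)}\,dt\Bigr)+o(1). \]
Together with \eqref{low}, this gives
\[ \limsup\frac1M\int_0^M\!\!\int\omega\,\Xi^2d\mu\,dt\le C\delta_2+C_{\chi,I}\bigl(M^{-1}+\epsilon_I(M)^{1/2}+\epsilon_I(M)\bigr). \]
Choose $\delta_2$, and then $M$, so that the right side is less than $\delta_1$. If no $\eta_0$ worked for this $M$, a sequence of counterexamples would contradict the last estimate.
\end{proof}

\subsection{Formation of a Singularity}

\begin{pro}\label{close}
Let $\eta$ be small enough. Suppose that $u_0(\lambda(0))=\ell/2$, $\nu(0)>0$ and $\mathcal D(0)<D(0)/4$. Then \eqref{boot} holds on the whole maximal interval $[0,T)$.
\end{pro}

\begin{proof}
Under \eqref{boot} we have $u_r(t,\lambda)>0$, so the implicit function theorem continues $\lambda(t)$. By \eqref{ode}, $b\approx\nu$ cannot vanish while $\lambda>0$, and $\lambda$ cannot vanish before time $T$. It therefore suffices to improve $\mathcal D\le D$.

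Suppose \eqref{boot} holds on $[0,t]$. By \eqref{ode}, $(D^2)^{\textstyle\cdot}\ge c_0(b/\lambda)D^2$, where $c_0>0$ is independent of $K$, $R$ and $\eps$. Split $[0,t]$ into intervals $[t_i,t_i+M\lambda(t_i)]$ and one shorter final interval. On each of them, $b$, $\lambda$ and $D$ vary by a factor $1+O(M\eps)$.

On a complete interval, $D^2$ increases by at least $\frac12c_0M\,b(t_i)D(t_i)^2$. By Lemmas \ref{energy} and \ref{avg}, $\mathcal H$ increases by at most $C(\delta_1+\eta)M\,b(t_i)D(t_i)^2$. Fix $\delta_1$ small, which fixes $M$, and then take $\eta$ small. The increase of $\mathcal H$ is then at most $\frac1{16}$ of the increase of $D^2$. On the final interval $\mathcal H$ changes by $O(M\eps D^2)$. Summing,
\[ \tfrac12\mathcal D(t)^2\le\bigl(\tfrac1{32}+\tfrac1{16}+CM\eta\bigr)D(t)^2 . \]
So $\mathcal D\le D/2$ when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
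\emph{The data.} Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\nu_0>0$ put
\[ u_0=\ell-\chi(\nu_0r)(\ell-Q),\qquad p_0=\nu_0\,\chi(\nu_0r)\,rQ' . \]
The constraint is a linear equation for $w^2$. Subtract the equation for $w_Q^2$, and use $\kappa>1$. This gives
\[ |w-w_Q|+r|\p_r(w-w_Q)|\lesssim\nu_0^2\min(1,r^2). \]
So the data are admissible.

For $r\le1/\nu_0$ we have $W=(w-w_Q)Q'$, and we recall that $A_Q(rQ')=0$. For $r\ge1/\nu_0$ we have
\[ |BW|\lesssim r^{-\kappa-2},\qquad |W|\lesssim r^{-\kappa-1},\qquad|Ap_0|\lesssim\nu_0r^{-\kappa-1}. \]
Taking $\lambda(0)=1$, we conclude that $\mathcal D(0)\lesssim\nu_0^2$ and $\eps\approx b(0)\approx\nu(0)\approx\nu_0$.

Now choose $K$ large, then $R$ large, then $\nu_0$ small. The hypotheses of Proposition \ref{close} hold, with $\eta$ as small as we like. They are strict inequalities, so they persist under small perturbations.

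\emph{Finite time.} By \eqref{ode}, $-(\lambda/b)^{\textstyle\cdot}\approx1$. So $T<\infty$.

We claim that $\lambda\to0$. Otherwise $z$ is bounded on $[0,T)$, by \eqref{size}. By Lemma \ref{orb}, $F(u)/(wu)\ge k-\frac14$ when $r/\lambda$ is below a fixed small constant. Integrate $u_x=(F(u)+rW)/w$ towards the axis. This gives, uniformly in $t$,
\[ |u|=O\bigl(r^{\min(1,\,k-1/4)}\bigr). \]
If $k\ge2$, then $\e$ is bounded, which contradicts Proposition \ref{local}. If $k=1$, then \eqref{excess} shows that $\Ec=0$, which contradicts Proposition \ref{reg}.

\emph{The rate.} By \eqref{ode}, $b\ge b(0)(\lambda/\lambda(0))^{C\eta}$. So $\lambda/b\to0$, and hence $\lambda/b\approx T-t$. For small $\eta$ this gives the stated lower bound on $\lambda$.

It also gives $2\lambda<r_O$. By Lemma \ref{orb}, the annulus $[\lambda,2\lambda]$ carries a fixed amount of energy. So $\Ec>0$, and Lemma \ref{ext} forces $\lambda=o(T-t)$. Hence $b\to0$. By \eqref{excess} and \eqref{size},
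\[ E^O(t)\le E_*+C\bigl(b^2+(T-t)^2D^2\bigr)\le E_*+CK^2b^2 . \]
Theorem \ref{A} now gives $\Ec=E_*$.

The curve $r=\lambda(t)$ is timelike, since $|\dot\lambda|\lesssim\eps$. The scalar curvature is $\alpha(q^2+s^2-p^2)$. On the curve, $s=F(\ell/2)/\lambda$ and $z\lesssim\eps/\lambda$, so the curvature is comparable to $\lambda^{-2}$. The closeness of $u$ to $Q$ is Lemma \ref{orb}.

\emph{Data that vanish for large $r$.} Let $\alpha E_*<\pi$, and take the data above. For $r\ge R_0$, say, they have $u_0=\ell$, $p_0=0$ and $w=w_-$. If $\nu_0$ is small, then $w_->\alpha G(\ell)$. So the equation
\[ r\tilde Q'=-\frac{F(\tilde Q)}{w_--\alpha G(\ell)+\alpha G(\tilde Q)} \]
has a solution that decreases from $\ell$ to $0$, with power rates at both ends. It satisfies the constraint with $p=0$ and with $w$ equal to the denominator, and it has energy $E_*$.

Cut off $\tilde Q$ so that it equals $\ell$ near $0$ and $0$ near infinity. This changes the energy by an arbitrarily small amount. Dilate it so that it equals $\ell$ on $r\le R_0+3T$, and use it in place of $u_0$ for $r\ge R_0$. The new data are admissible, and their energy is as close to $2E_*$ as we like.

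Since $n\le1$, the new solution agrees with the old one for $r\le R_0+3T-t$. By Lemma \ref{ray} and Proposition \ref{local}, it is smooth on $[0,T)$. So it concentrates the energy $E_*$ at $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
All data have $E<2\pi/\alpha$. If $\alpha E_*\ge2\pi$, then $\Ec\le E<E_*$, so $\Ec=0$ by Theorem \ref{A}(i) and (ii). If $\alpha E_*\ge\pi$, then $E<2E_*$, and Theorem \ref{A}(iii) applies to data that vanish for large $r$. When either inequality fails, $N$ has finite area and so is compact. Theorem \ref{B} then provides the required singular solutions. The statement for $k=1$ follows from Proposition \ref{reg}.
\end{proof}

\section{Outlook}

The following questions are not settled here.
\begin{description}
\item[Open Problem 1.] Let $N$ be noncompact and of finite area, a case that is also excluded in \cite{Gu,AGS}. Theorem \ref{A} rules out concentration when $\alpha E_*\ge\pi$. We do not know whether it can occur when $\alpha E_*<\pi$.
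\item[Open Problem 2.] Our concentration results hold for every $k$. The passage from non-concentration to smoothness uses Theorem \ref{AGS}, which is proved for $k=1$. Its authors remark that their argument extends to all $k$, and Proposition \ref{reg} would extend with it. We have not proved geodesic completeness for the new targets.
\item[Open Problem 3.] Determine the exact rate of collapse, and decide whether $m\ge2$ can occur in Theorem \ref{A}.
\end{description}

\end{document}
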